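\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}_f}
\newcommand{\W}{\mathcal W}
\newcommand{\Lie}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\bg}{\bar g}
\newcommand{\barf}{\bar f}
\newcommand{\bnu}{\bar\nu}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Convergence of the Ricci flow toward a unique noncompact soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
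\maketitle

\begin{abstract}
We study the $\tau$-flow on a closed manifold without any bound on its curvature or diameter. We prove that a complete limit soliton of bounded curvature, compact or not, is the only limit if it is integrable or has no formal deformations. In the first case the convergence is exponential. Nothing is assumed about the shape of its ends. We also prove uniqueness for products $N\times\R^m$ satisfying an explicit inequality. These include the products with the Feldman--Ilmanen--Knopf, Koiso--Cao and Wang--Zhu solitons of dimension four.
\end{abstract}

\section{Introduction}

Let $G(s)$, $s\in[-\tau,0)$, solve Hamilton's Ricci flow equation $\partial_sG=-2\Ric$ on a closed connected manifold $M^n$. The magnified metrics $g(t)=e^{t/\tau}G(-\tau e^{-t/\tau})$ solve the $\tau$-flow equation
\begin{equation}\label{flow}
\partial_tg=-2\Ric+\tfrac1\tau g,\qquad t\in[0,\infty).
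\end{equation}
We scale so that $\tau=1$. Seen from a fixed singular point, the limits of $g(t)$ along sequences $t_i\to\infty$ are shrinking gradient solitons, possibly with singularities \cite{Bam}. It is a basic question whether they depend on the sequence.

Sesum \cite{Se} showed that they do not, and that the convergence is exponential, when the curvature and diameter of $g(t)$ stay bounded and one limit is integrable. These bounds make the limit compact, and the compact case is now well understood. Integrability was removed by means of a \L ojasiewicz inequality \cite{SW,Ac}. Chan, Ma and Zhang \cite{CMZ} only need one smooth compact limit, and Li \cite{Li1} found the exact rates.

For noncompact limits of general Ricci flows, uniqueness is known for two shapes at infinity. The first is that of a cylinder. After the work of Colding and Minicozzi \cite{CM}, Fang and Li \cite{FL} and others, Li \cite{Li2} settled all products of a compact Einstein manifold with $\R^m$, and their free finite quotients. The second is that of a cone, settled by Li, Yan and Zhang \cite{LYZ}. Each proof relies on the shape in question.

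We will prove the following theorem, whose first two cases prescribe no shape at all. In it $K(X)$ is the finite dimensional space of infinitesimal deformations of a soliton $X$. Roughly, $X$ is \emph{integrable} if $K(X)$ is tangent to a family of solitons with uniformly bounded curvature. It is \emph{formally rigid} if it cannot be deformed even as a formal power series. Precise definitions, including that of the potential $f(t)$ attached to the singular point, are in section 2.

\begin{theorem}\label{main}
Let $g(t)$ be any solution of \eqref{flow} on a closed manifold. Assume that some limit soliton $(X,\bg,\barf)$ has bounded curvature and satisfies one of the following.
\begin{enumerate}
\item[(a)] $X$ is integrable.
\item[(b)] $X$ is formally rigid.
\item[(c)] $X=N\times\R^m$, where $N$ is compact or $K(N)=0$. If $m\ge1$ we also require, with $f^\circ=f_N-\int f_N\,d\nu_N$, that
\begin{equation}\label{sign}
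\int_N(f^\circ+d)|h|^2\,d\nu_N>0
\end{equation}
for every integer $d\ge1$ and every nonzero $h\in L^2(\nu_N)$ with $\Delta_fh+2\Rm(h)=\frac d2h$.
\end{enumerate}
Then $X$ is the only limit soliton. There is $\beta=\beta(X)>0$ such that, for each compact domain $D\subset X$ and all large $t$, there are embeddings $\phi_t:D\to M$ with $f(t)\circ\phi_t\to\barf$ smoothly and, for every $j$,
$$|\phi_t^*g(t)-\bg|_{C^j(D)}\le C_{j,D}\begin{cases}e^{-\beta t}&\text{in case (a)},\\ t^{-\beta}&\text{in cases (b), (c).}\end{cases}$$
Moreover, if $\Theta_t$ is the flow of $-\nabla f(t)$, there is an embedding $\phi:D\to M$, independent of $t$, such that $(\Theta_t\circ\phi)^*(g(t),f(t))\to(\bg,\barf)$ smoothly.
\end{theorem}

\begin{corollary}\label{examples}
The conclusions of Theorem \ref{main} hold if some limit soliton is $N\times\R^m$, $m\ge1$, where $N$ is a compact soliton with $f^\circ>-1$. This includes the four dimensional Koiso--Cao and Wang--Zhu solitons. They also hold, with $\beta=1$, if $N$ is the four dimensional Feldman--Ilmanen--Knopf soliton.
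\end{corollary}

Case (a) is Sesum's theorem with both bounds on the flow removed and the limit allowed to be noncompact (see Remark \ref{usual}). Case (c) contains the uniqueness of compact limits. Since $f^\circ=0$ on an Einstein manifold, it also contains Li's uniqueness theorem for products. The three named solitons give products that are neither Einstein cylinders nor asymptotically conical. We do not prove uniqueness for all noncompact solitons. In particular, we recover the result of \cite{LYZ} only for those conical solitons that fall under (a)--(c).

Several ideas are borrowed. Improving the reference soliton by a blow-up argument goes back to Allard and Almgren \cite{AA}, and the finite dimensional reduction to Simon \cite{Si}. The alternation of extension and improvement is due to Colding, Ilmanen and Minicozzi \cite{CIM}. Comparison with a family of approximate solutions appears in \cite{Sz}, and finite order reductions for a noncompact model appear in \cite{BL}. Obstructions of finite order for compact solitons were studied in \cite{LZ}. The closest work is \cite{Li2}, which iterates over time blocks along a variational family of Einstein cylinders. The slice, the cut-off families and the radial obstruction in subsections 3.3 and 3.4 have counterparts there, due to Fang and Li (see \cite[Section 2]{Li2}). What is new here is a convergence argument valid on any soliton of bounded curvature, its use with obstructions of arbitrary order, and the obstruction formula of Lemma \ref{cubic} for factors that are not Einstein.

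\medskip\noindent{\it Outline of the proof of Theorem \ref{main}}\medskip

In all three cases $X$ lies in a finite dimensional family of approximate solitons whose failure to be solitons is a true obstruction. We measure the distance $\ep$ from $g(t)$ to this family in a norm that lets errors grow like $\ep e^{f/100}$. Three things happen in five units of time.
\begin{itemize}
\item In a suitable gauge the controlled region expands, and the weight improves to $e^{f/300}$.
\item The entropy comes within $C\ep^{1+\theta}$ of its limit, for a fixed $\theta>0$.
\item The distance is halved, unless the entropy has increased by a fixed multiple of $\ep^2$.
\end{itemize}
The gain in the weight reduces the last assertion to a linear problem on a compact set. This is why the ends play no role. Together the assertions make the distances summable.

Section 2 contains notation, known results and definitions. Subsections 3.1 and 3.2 prove convergence when such a family exists, and subsections 3.3 and 3.4 construct the families.

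\section{Background}

For a metric $g$ and a function $f$ put $d\nu=(4\pi)^{-n/2}e^{-f}dV_g$. The pair is \emph{normalized} if $\nu$ has mass one. Let
$$E=\Ric+\nabla^2f-\tfrac12g,\qquad V=2\Delta f-|\nabla f|^2+R+f-n.$$
Perelman's functional is $\W=\int(|\nabla f|^2+R+f-n)\,d\nu=\int V\,d\nu$. We write $\Delta_f=\Delta-\nabla_{\nabla f}$, $\dv=e^f\operatorname{div}e^{-f}$ and $L=\Delta_f+2\Rm$. The Bianchi identity reads $\nabla V=2\dv E$. The variations in the direction $(\delta g,\delta f)=(h,k)$ are
\begin{align}
DE(h,k)&=-\tfrac12Lh+\tfrac12\Lie_{\dv h}\,g+\nabla^2(k-\tfrac12\tr h)+\tfrac12(Eh+hE),\label{DE}\\
DV(h,k)&=\dv\dv h-\langle E,h\rangle+(2\Delta_f+1)(k-\tfrac12\tr h).\label{DV}
\end{align}
Hence $D\W=-\int\langle E,h\rangle\,d\nu+\int V\,\delta(d\nu)$ for variations that preserve the mass. A \emph{soliton} is a complete, connected, normalized pair with $E=0$.

A singular point is specified by a limit of conjugate heat kernels of $G$ based at points $(x_i,s_i)$ with $s_i\uparrow0$. We fix one. It gives normalized pairs $(g(t),f(t))$ with $\partial_tf=|\nabla f|^2-\tr E$. We denote their measures, defects and entropies by $\nu_t$, $E(t)$ and $\W(t)$. The norm $\|E(t)\|$ is that of $L^2(\nu_t)$. By the maximum principle, $R\ge-C$.

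\begin{theorem}[Perelman \cite{Pe}, Hein--Naber \cite{HN}]\label{known}
We have $\frac d{dt}\W=2\|E\|^2$ and $\int(|\nabla f|^2+R)\,d\nu_t\le n/2$. For all functions $u$ and all sets $A_1,A_2\subset M$,
$$\operatorname{Var}_{\nu_t}(u)\le2\int|\nabla u|^2d\nu_t,\qquad \nu_t(A_1)\nu_t(A_2)\le e^{-d_t(A_1,A_2)^2/8}.$$
\end{theorem}

It follows that $\|f(t)\|_{L^2(\nu_t)}\le C$ whenever $|f(t)|$ is bounded on a set of definite measure.

\begin{theorem}[Pseudolocality \cite{Pe,Lu}]\label{pseudo}
Given $n$ and $v>0$ there is $\eta>0$ with the following property. Suppose a Ricci flow on a closed $n$-manifold initially satisfies $|\Rm|\le r^{-2}$ on $B(x,r)$ and $\operatorname{Vol}B(x,r)\ge vr^n$. Then $|\Rm|(x,s)\le(\eta r)^{-2}$ for $0\le s\le(\eta r)^2$, as long as the flow exists.
\end{theorem}

\begin{definition}\label{limit}
A soliton $(X,\bg,\barf)$ is a \emph{limit soliton} if, for some $t_i\to\infty$, the pullbacks of $(g(t_i),f(t_i))$ by embeddings of open sets exhausting $X$ converge to $(\bg,\barf)$ in $C^\infty_{loc}$.
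\end{definition}

These are the smooth tangent flows of \cite{Bam}. If $g(t)$ has bounded curvature, they exist and have bounded curvature \cite{MM}. Put $\mu=\W(\bg,\barf)=\int\barf\,d\bnu-n/2$. Theorem \ref{known} gives $\W(t_i)\le\int f\,d\nu_{t_i}-n/2$, and the right side tends to $\mu$ by the $L^2$ bound on $f$. By monotonicity,
\begin{equation}\label{below}
\W(t)\le\mu\quad\text{for all }t.
\end{equation}

From now on $X$ is a soliton with bounded curvature, $o\in X$ is fixed, and $r=d(o,\cdot)$. All derivatives of the curvature are bounded by Shi's estimates, and the injectivity radius is bounded below by noncollapsing \cite{CN}. We have $|\barf-r^2/4|\le C(1+r)$ by \cite{CZ}. With $f^\circ=\barf-\int\barf\,d\bnu$, the usual soliton identities are
$$f^\circ=R+|\nabla\barf|^2-\tfrac n2,\qquad\Delta_ff^\circ=-f^\circ,\qquad L\Ric=\Ric.$$
We also use the following commutation rules (see \cite{CM}), in which $P=\Delta_f+\frac12$:
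\begin{equation}\label{comm}
\begin{gathered}
\Delta_f\nabla u=\nabla Pu,\qquad \dv\Lie_Y\bg=PY+\nabla\dv Y,\\
L\Lie_Y\bg=\Lie_{PY}\bg,\qquad\dv Lh=P\dv h.
\end{gathered}
\end{equation}
Call a function \emph{linear} if it has zero Hessian and zero mean. By Bochner's formula the linear functions form the kernel of $P$ on functions.

Let $\PP$ be the space of tensors $u$ with $|\nabla^ju|\le C_j(1+r)^p$ for some $p$ and all $j$. Put
$$K=K(X)=\{h\in L^2(\bnu):Lh=0,\ \dv h=0\}.$$

\begin{lemma}\label{linear}
\begin{enumerate}
\item The operators $\Delta_f$ and $L$ have discrete spectrum in $L^2(\bnu)$. If $u\in L^2(\bnu)$ and $(\Delta_f-\lambda)u$ or $(L-\lambda)u$ is in $\PP$, then $u\in\PP$.
\item Every symmetric $2$-tensor $h\in\PP$ is $h_0+\Lie_Y\bg$ with $h_0,Y\in\PP$ and $\dv h_0=0$.
\item Suppose $DE(h,k)=0$ and $|\nabla^jh|+|\nabla^jk|\le C_je^{\barf/10}$ for all $j$. Then
$$(h,k)=(h_0,\tfrac12\tr h_0)+(\Lie_Y\bg,Y\barf)+(0,c)$$
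for some $h_0\in K$, some smooth vector field $Y$ and some constant $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Integration by parts gives $\int|\nabla\barf|^2y^2d\bnu\le C\int(|\nabla y|^2+y^2)d\bnu$. So the spectrum is discrete, and the first Dirichlet eigenvalue of $\{\barf>a\}$ tends to infinity with $a$.

For $a$ large, on $\{\barf>a\}$ we have $\Delta_f|u|\ge-\Lambda|u|-C\barf^p$ weakly, where we may take $p>\Lambda+2$. We also have $\Delta_f\barf^p\le-(p-1)\barf^p$ there. For large $A$, the function $y=|u|-A\barf^p$ is negative on $\{\barf=a\}$ and satisfies $\Delta_fy\ge-\Lambda y$. Testing with $y_+$ gives $y\le0$. Pulling back by the flow of $\nabla\barf$ turns the equation into a parabolic one with bounded coefficients. Interior estimates then bound the derivatives.

(2) By (1), $\dv h=\nabla u+Z$ with $u,Z\in\PP$ and $\dv Z=0$. We take $u$ with mean zero. The field $\dv h$ is orthogonal to Killing fields, so $u$ is orthogonal to linear functions, and we can solve $2Pu_1=u$. By \eqref{comm}, $P$ preserves the splitting into gradients and $\dv$-free fields, and the $\dv$-free fields in its kernel are Killing. So we can solve $PZ_1=Z$ with $\dv Z_1=0$. Take $Y=\nabla u_1+Z_1$.

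(3) By \eqref{DE}, $Lh=\Lie_Z\bg$ with $Z\in H^1(\bnu)$. Write $Z=PY_1+Z_0$ with $PZ_0=0$. Then $L(h-\Lie_{Y_1}\bg)=\Lie_{Z_0}\bg$ lies in both the kernel and the range of $L$, so it vanishes. By (1) and (2), $h-\Lie_{Y_1}\bg=h_0+\Lie_{Y_2}\bg$ with $\dv h_0=0$. The tensor $Lh_0$ is $\dv$-free and is a Lie derivative, so it is zero.

After subtracting the terms coming from $h_0$ and $Y_1+Y_2$, we are left with a pair $(0,k_1)$ with $\nabla^2k_1=0$. Thus $k_1=c+\alpha$ with $\alpha$ linear. Finally $\alpha=Y_3\barf$ for the Killing field $Y_3=2\nabla\alpha$.
\end{proof}

For pairs $(g_z,f_z)$ on $X$ we use the symbols $E_z,V_z,\W_z,\nu_z,r_z$. We write $T=\OO(a)$ if
$$|\nabla^jT|\le C_{j,\eta}\,a\,e^{\eta f_z}\quad\text{for all }j\ge0,\ \eta>0,$$
where norms and derivatives refer to $g_z$, and the constants do not depend on $z$.

\begin{definition}\label{family}
A \emph{full family} consists of complete normalized pairs $(g_z,f_z)$ on $X$, for $z$ near $0$ in a Euclidean space, with $(g_0,f_0)=(\bg,\barf)$. It is required to be $C^1$ in $z$ with values in $C^\infty_{loc}$, and to satisfy the following, uniformly in $z$.
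\begin{enumerate}
\item[(F1)] $|\nabla^j\Rm|+|\nabla^{j+2}f_z|\le C_j$ for $j\ge0$, $\operatorname{inj}\ge1/C$, $|E_z|\le\frac14$, and
$$\tfrac15r_z^2-C\le f_z\le\tfrac13r_z^2+C,\qquad|\nabla f_z|^2\ge\tfrac34f_z-C.$$
\item[(F2)] $\partial_z(g_z,f_z)=\OO(1)$.
\item[(F3)] For each $h\in K$, the pair $(h,\frac12\tr h)$ is tangent to the family at $z=0$, up to a pair $(\Lie_Y\bg,Y\barf)$.
\end{enumerate}
The soliton $X$ is \emph{integrable} if it has a full family consisting of solitons.
\end{definition}

For solitons, (F1) is just a uniform curvature bound. The metrics $g_z$ need not be close to $\bg$ at infinity. If $K=0$, then $X$ is integrable, with the family consisting of one point.

\begin{definition}
$X$ is \emph{formally rigid} if every formal solution
$$\Big(\bg+\sum_{j\ge1}s^jh_j,\ \barf+\sum_{j\ge1}s^jk_j\Big)$$
of $E=0$ with $h_j,k_j\in\PP$ and $\dv h_j=0$ has $h_j=0$ for all $j$.
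\end{definition}

\section{Uniqueness of a noncompact limit soliton}

We will derive the three cases of Theorem \ref{main} from one condition.

\begin{definition}
$X$ is \emph{weakly integrable}, with exponent $\theta\in(0,1]$, if there are a full family and a function $e(z)\ge0$ with $e(0)=0$ such that:
\begin{enumerate}
\item[(W1)] $E_z=\OO(e(z))$;
\item[(W2)] if $z_i\to0$ and $e(z_i)>0$, no $C^\infty_{loc}$ limit of $E_{z_i}/e(z_i)$ is orthogonal to $K$;
\item[(W3)] $|\W_z-\mu|\le Ce(z)^{1+\theta}$.
\end{enumerate}
\end{definition}

Along a full family of solitons $\W_z$ is constant, by the first variation formula. So an integrable soliton is weakly integrable, with $e\equiv0$ and $\theta=1$.

\begin{theorem}\label{general}
The conclusions of Theorem \ref{main} hold for every weakly integrable limit soliton. The rate is exponential if $\theta=1$, and it is $t^{-\theta/(1-\theta)}$ otherwise.
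\end{theorem}

\subsection{The construction of a gauge on expanding regions}

Fix a family as above and a small smooth ball $B$ around $o$. We always write $\ell=\log(1/\ep)$.

\begin{definition}
A time $t$ is \emph{$(z,\ep)$-good} if $e(z)\le\ep$ and there are a smooth embedding $\phi:\{f_z<50\ell\}\to M$ and a number $|c|\le1$ such that
$$|\nabla^j(\phi^*g(t)-g_z)|\le\ep e^{f_z/100}\quad(j\le10),\qquad\|f(t)\circ\phi-f_z-c\|_{L^2(B,\bg)}\le\ep.$$
\end{definition}

A good time stays good when $\ep$ is increased. The first bound is at most $\ep^{1/2}$ on the domain of $\phi$. In what follows $|z|+\ep$ is small, and constants do not depend on $t,z,\ep$. The symbol $o(1)$ denotes a quantity that tends to zero, uniformly, with $|z|+\ep$.

Let $\Phi_s$ be the flow of $\nabla f_z$ and let $\Omega_s=\Phi_s(\{f_z<40\ell\})$. By (F1), $e^{-s/2}f_z\circ\Phi_s$ increases with $s$ where $f_z$ is large. Hence $\Omega_s\supset\{f_z<40e^{s/2}\ell\}$.

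\begin{proposition}\label{gauge}
Let $t$ be $(z,\ep)$-good. There is a smooth family of embeddings $\phi_s:\Omega_s\to M$, $0\le s\le8$, with $\phi_0=\phi$, such that $\tilde g=\phi_s^*g(t+s)$ and $h=\tilde g-g_z$ have these properties.
\begin{enumerate}
\item $h=o(1)$ in $C^4(\Omega_s)$, and $\partial_s\phi_s=d\phi_s(U-\nabla f_z)$, where $U^k=\tilde g^{ij}(\Gamma(\tilde g)-\Gamma(g_z))^k_{ij}$.
\item $|\nabla^jh|\le C_j\ep\exp(e^{-s/2}f_z/30)$ if $j\le2$ or $s\ge1$.
\end{enumerate}
In particular, for $s\ge5$ and all $j$,
\begin{equation}\label{gain}
|\nabla^jh|\le C_j\ep e^{f_z/300}\quad\text{on }\{f_z<400\ell\}.
\end{equation}
\end{proposition}

\begin{proof}
The metrics $\hat g(s)=\Phi_s^*g_z$ satisfy
$$\partial_s\hat g=2\Phi_s^*\nabla^2f_z=-2\Ric(\hat g)+\hat g+2\Phi_s^*E_z.$$
By (F1) they have bounded geometry and are uniformly equivalent, with all derivatives, for $s\le8$. On the domain of $\phi$ we have $f_z\circ\Phi_s\le C\ell$. So (W1) shows that $\Phi_s^*E_z=o(1)$ there, in every $C^j$.

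\medskip\noindent\emph{Step 1. We have $\phi^*g(t+s)-\hat g(s)=o(1)$ in $C^7$ on $\{f_z<48\ell\}$, for $s\le8$.}

Suppose this fails at points $x_i$, along a sequence with $|z_i|+\ep_i\to0$. The distance from $x_i$ to $\{f_{z_i}\ge50\ell_i\}$ tends to infinity. A subsequence of $(X,\hat g_i(s),x_i)$ converges to a complete solution $\hat g_\infty$ of \eqref{flow} on $[0,8]$ with bounded geometry. In the same charts, $\phi_i^*g(t_i)\to\hat g_\infty(0)$ in $C^{10}_{loc}$.

By Theorem \ref{pseudo} there are $s_0>0$ and $C$, depending only on the bounds for $\hat g_\infty$, such that $|\Rm|(g(t_i+s))\le C$ for $s\le s_0$ on any given compact set, once $i$ is large. Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} control eight derivatives of the curvature. Integrating the flow equation bounds the metrics in $C^8$.

So a subsequence converges in $C^7_{loc}$ to a complete solution of bounded curvature starting at $\hat g_\infty(0)$. Such solutions are unique \cite{ChZ,Ko}, and the energy proof in \cite{Ko} applies at this regularity. The limit is therefore $\hat g_\infty$ on $[0,s_0]$. We can now repeat the argument from time $s_0$, with the same step length, since the eight curvature derivatives are still bounded. After finitely many steps we reach $s=8$, a contradiction.

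\medskip\noindent\emph{Step 2. The gauge.}

Use a cutoff function of $f_z/\ell$ to glue $\phi^*g(t+s)$, on $\{f_z\le46\ell\}$, to $\hat g(s)$, on $\{f_z\ge47\ell\}$. This gives metrics $g'(s)$ on $X$ with $g'-\hat g=o(1)$ in $C^7$ and $\partial_s(g'-\hat g)=o(1)$ in $C^5$. Consider the harmonic map flow
$$\partial_s\Psi=\Delta_{g'(s),\hat g(s)}\Psi,\qquad\Psi_0=\mathrm{Id}.$$
Writing $\Psi=\exp Z$ makes this a semilinear parabolic system on a manifold of bounded geometry, solved by $Z=0$ when $g'=\hat g$. Schauder theory and the implicit function theorem give a solution on $[0,8]$ with $Z=o(1)$ in $C^5$. In particular each $\Psi_s$ is a diffeomorphism.

Put $\phi_s=\phi\circ\Psi_s^{-1}\circ\Phi_s^{-1}$ on $\Phi_s(\{f_z<45\ell\})$. Property (1) holds there, and
$$\partial_s\tilde g=-2\Ric(\tilde g)+\tilde g+\Lie_{U-\nabla f_z}\tilde g.$$
Let $\square=\partial_s-\tilde g^{ij}\nabla_i\nabla_j+\nabla_{\nabla f_z}$, with the connection of $g_z$. The usual expansion of the Ricci--DeTurck operator gives
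\begin{equation}\label{heq}
\square h=-2E_z+h+\Rm*h+\nabla^2f_z*h+\nabla h*\nabla h,
\end{equation}
where the contractions have coefficients that are smooth functions of $h$.

\medskip\noindent\emph{Step 3. The weighted estimate.}

Since $h$ is small, \eqref{heq} implies $\square|h|^2\le C|h|^2+|E_z|^2$. Let
$$b=\ep^2\exp\big(af_z+\Lambda(1+s)\big),\qquad a=e^{-s/2}/20.$$
By (F1),
$$\square b/b\ge\Lambda-C+a\big(\tfrac9{10}|\nabla f_z|^2-\tfrac12f_z\big)\ge\Lambda-C'.$$
By (W1), $|E_z|^2\le Cb$. So for a large fixed $\Lambda$, the function $b$ is a supersolution and dominates $|h|^2$ at $s=0$. On $\Phi_s(\{f_z=44\ell\})$ we have $af_z\ge2\ell$, hence $b\ge1$. The maximum principle gives
$$|h|\le C\ep\exp(e^{-s/2}f_z/40)\quad\text{on }\Phi_s(\{f_z\le44\ell\}).$$

Pulling back by $\Phi_s$ removes the drift from \eqref{heq}. We regard the result as a linear system for $\Phi_s^*h$. Its coefficients are bounded in H\"older norm, and by bootstrapping they have bounded derivatives of all orders for $s\ge\frac12$. On a backward unit parabolic cylinder, $y=e^{-s/2}f_z\circ\Phi_s$ exceeds its value $y_0$ at the vertex by at most $C(1+|y_0|^{1/2})$. Local Schauder estimates, using the initial bounds when $s\le1$, now give (2).
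\end{proof}

The potential solves a backward equation, so it cannot be propagated in the same way. We control it through
$$\delta(t)^2=\W(t+8)-\W(t)=2\int_0^8\|E(t+s)\|^2ds.$$

\begin{lemma}\label{potential}
Let $t$ be $(z,\ep)$-good, with $\delta(t)\le\ep$. Put $\tilde f=f(t+s)\circ\phi_s$ and $k=\tilde f-f_z-c$. Then $c=o(1)$. On every compact domain $D$ we have $\tilde f-\barf=o(1)$, in $C^2$ for $s\in[0,7]$ and in every $C^j$ for $s\in[1,7]$. For $s\le7$,
\begin{gather}
\|k(s)\|_{H^2(D)}\le C_D(\ep+\|E(t+s)\|),\label{kest}\\
\nu_{t+s}\big(M\setminus\phi_s\{f_z<\lambda\}\big)\le Ce^{-\lambda/3}\quad\text{if }\lambda\le40e^{s/2}\ell.\label{tail}
\end{gather}
\end{lemma}

\begin{proof}
Consider any sequence with $|z|+\ep\to0$ and $c\to c_\infty$. The functions $e^{-\tilde f}$ solve linear backward parabolic equations with convergent coefficients, and they are locally bounded in $L^1$. A subsequence converges on $X\times[0,8)$ to a solution $v\ge0$, locally in $C^2$, and smoothly for $s\ge1$. On $B$ we have $v(0)=e^{-\barf-c_\infty}$. By the strong maximum principle, $\{v>0\}=X\times[0,s_*)$ for some $s_*>0$.

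On this set the limit of $E$ vanishes, since $\delta\to0$. Thus $k_\infty=-\log v-\barf-c_\infty$ satisfies
$$\nabla^2k_\infty=0,\qquad\partial_sk_\infty=\langle\nabla\barf+\nabla k_\infty,\nabla k_\infty\rangle.$$
Functions with zero Hessian form a finite dimensional space, and they are determined by their values on $B$. So $k_\infty(0)=0$, and Gronwall's inequality gives $k_\infty\equiv0$. By continuity $s_*=8$.

In particular $\nu_{t+s}(\phi_sB)\ge1/C$. The set $\{f_z<\lambda\}$ contains the ball $\{r_z^2<3(\lambda-C)\}$, and $h=o(1)$. So \eqref{tail} follows from the concentration inequality of Theorem \ref{known}. Hence no mass is lost in the limit, and $c_\infty=0$.

It remains to prove \eqref{kest}. We may assume that $D$ is smooth, connected and contains $B$. On $D$, Proposition \ref{gauge} and the equation for $f$ give
$$\nabla^2_{\tilde g}k=\phi_s^*E(t+s)+O(\ep),\qquad\partial_sk=\langle\nabla\tilde f,\nabla k\rangle_{\tilde g}-\phi_s^*\tr E(t+s)+O(\ep).$$
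By Rellich's theorem, $\|k\|_{H^2(D)}\le C_D(\|k\|_{L^2(B)}+\|\nabla^2k\|_{L^2(D)})$. So the first equation yields
$$\|k\|_{H^2(D)}\le C_D(\|k\|_{L^2(B)}+\ep+\|E\|).$$
The second equation and Gronwall's inequality then give $\|k\|_{L^2(B)}\le C\ep$.
\end{proof}

\subsection{The weakly integrable case}

For each $t$ we can choose $s\in[5,6]$ with $\|E(t+s)\|\le\delta(t)$. We denote such a time $t+s$ by $t'$.

\begin{lemma}\label{entropy}
If $t$ is $(z,\ep)$-good and $\delta(t)\le\ep$, then $\W(t')\ge\W_z-C\ep^2$. In particular $\mu-\W(t')\le C\ep^{1+\theta}$.
\end{lemma}

\begin{proof}
Identify $\{f_z<400\ell\}$ with its image under $\phi_s$, and write $g,f,\nu$ for the data at time $t'$. By \eqref{tail} and (F1), the complement of $\{f_z<90\ell\}$ has measure at most $C\ep^{30}$ for both $\nu$ and $\nu_z$. Also, $e^{f_z/10}$ has bounded integral over $\{f_z<400\ell\}$ for both measures. Let $\chi$ be a cutoff function of $f_z/\ell$, equal to $1$ on $\{f_z\le100\ell\}$ and to $0$ outside $\{f_z<101\ell\}$.

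Put $F=f_z+\log(dV_g/dV_{g_z})$, so that the measure of $(g,F)$ is $\nu_z$. Let $q=f-F$. We first claim that
\begin{equation}\label{gradq}
\int\chi^2|\nabla q|^2d\nu\le C\ep^2.
\end{equation}
We have $\nabla^2q=E(t')-E(g,F)$, and $|E(g,F)|\le C\ep e^{f_z/100}$ by \eqref{gain} and (W1). Hence $\int\chi^2|\nabla^2q|^2d\nu\le C\ep^2$.

Take a second cutoff $\chi_1$, equal to $1$ on the support of $\nabla\chi$ and supported in $\{90\ell<f_z<110\ell\}$. Then
$$\int\chi_1^2|\nabla f|^2d\nu=\int\big(\chi_1^2\Delta f+2\chi_1\langle\nabla\chi_1,\nabla f\rangle\big)d\nu,\qquad\Delta f=\tr E-R+\tfrac n2.$$
Since $R$ is bounded on the support of $\chi_1$, the left side is at most $C(\ep^{30}+\|E\|^2)$. As $|\nabla F|^2\le C\ell$ there, we get $\int|\nabla\chi|^2|\nabla q|^2d\nu\le C\ep^2$. By Theorem \ref{known}, the function $\chi|\nabla q|$ has variance at most $C\ep^2$. Its $L^2$ norm on $B$ is at most $C\ep$ by \eqref{kest}, and $\nu(B)\ge1/C$. This proves \eqref{gradq}.

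Let $u=\chi e^{-q/2}$, so that $u^2d\nu_z=\chi^2d\nu$. Then $\int u^2d\nu_z=1-O(\ep^{30})$ and $\int|\nabla u|^2d\nu_z\le C\ep^2$. Since $\Ric+\nabla^2f_z\ge\frac14g_z$, the logarithmic Sobolev and Poincar\'e inequalities of Bakry and \'Emery \cite{BE} give
\begin{equation}\label{uest}
\int u^2\log u^2\,d\nu_z\le C\ep^2,\qquad\|u-\chi\|_{L^2(\nu_z)}\le C\ep.
\end{equation}

The part of $\W(t')$ with weight $1-\chi^2$ is at least $-C\ep^2$, because $R\ge-C$ and $\|f\|_{L^2(\nu)}\le C$. For the other part we use the identity
$$|\nabla f|^2+R+f-n=V'+|\nabla q|^2+q-2\Delta_fF,\qquad V'=V(g,F).$$
Against $\chi^2d\nu$, the last term integrates by parts to $O(\ep^2)$. Moreover
$$\int\chi^2q\,d\nu=\int\chi^2\log\chi^2\,d\nu-\int u^2\log u^2\,d\nu_z\ge-C\ep^2.$$
Therefore
\begin{equation}\label{two}
\W(t')-\W_z\ge\int(V'-\W_z)(u^2-\chi^2)\,d\nu_z+\int(V'-\W_z)\chi^2d\nu_z-C\ep^2.
\end{equation}
Since $\nabla V_z=2\dv E_z$ and $V_z$ has mean $\W_z$, we have $V_z-\W_z=\OO(\ep)$. With \eqref{gain} this gives $|V'-\W_z|\le C\ep e^{f_z/100}$. So the first integral in \eqref{two} is $O(\ep^2)$, by \eqref{uest} and the Cauchy--Schwarz inequality. By \eqref{DV}, applied at $(g_z,f_z)$,
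$$|V'-V_z-\dv\dv h|\le C\ep^2e^{f_z/100}.$$
Integrating by parts, we see that the second integral is $O(\ep^2)$ as well. The last assertion follows from (W3).
\end{proof}

\begin{proposition}\label{improve}
There are $\ep_*\in(0,1)$ and $C$ with the following property. If $t$ is $(z,\ep)$-good, $|z|+\ep\le\ep_*$ and $\delta(t)\le\ep_*\ep$, then $t'$ is $(z',\ep/2)$-good for some $z'$ with $|z'-z|\le C\ep$.
\end{proposition}

\begin{proof}
It suffices to take a sequence with $|z|+\ep+\delta/\ep\to0$ and prove the conclusion along a subsequence, with some fixed $C$. We omit the index.

At time $t'$, by \eqref{gain}, \eqref{kest} and (W1), we may assume that $h/\ep\to h_\infty$ and $E_z/\ep\to E_\infty$ in $C^\infty_{loc}$, and that $k/\ep\to k_\infty$ weakly in $H^2_{loc}$. Since $\|E(t')\|=o(\ep)$,
$$E_\infty+DE(h_\infty,k_\infty)=0,\qquad|\nabla^jh_\infty|\le C_je^{\barf/300}.$$
The equation controls $\nabla^2k_\infty$, so $k_\infty$ is smooth and $|\nabla^jk_\infty|\le C_je^{\barf/200}$. By \eqref{DE} and integration by parts, $E_\infty$ is orthogonal to $K$. Now (W2) forces $e(z)=o(\ep)$, and so $E_\infty=0$.

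Lemma \ref{linear}(3) and (F3) give a parameter direction $\zeta$, a vector field $Y$ and a constant $c_1$ with
$$(h_\infty,k_\infty)=\partial_\zeta(g_z,f_z)|_{z=0}+(\Lie_Y\bg,Y\barf)+(0,c_1).$$
By (F2), $|\nabla^j\Lie_Y\bg|\le C_je^{\barf/300}$. The tensor $\nabla^2Y$ is a linear combination of $\Rm*Y$ and $\nabla\Lie_Y\bg$. Integrating along geodesics from $o$ costs a factor $e^{Cr}$, so $|\nabla^jY|\le C_je^{\barf/200}$.

Cut off $Y$ to a field $Y'$ that equals $Y$ on $\{\barf\le\Lambda\}$ and vanishes outside $\{\barf\le2\Lambda\}$. It obeys the same bounds, uniformly for large $\Lambda$. Let $\sigma$ be its flow at time $-\ep$, and put
$$\phi'=\phi_s\circ\sigma,\qquad z'=z+\ep\zeta,\qquad c'=c+\ep c_1.$$
Integrating (F2) along the segment from $z$ to $z'$ shows that $\{f_{z'}<50\log(2/\ep)\}\subset\{f_z<51\ell\}$. It also shows that on the latter set $f_{z'}-f_z=o(1)$ and $|\nabla^j(g_{z'}-g_z)|\le C_j\ep e^{f_z/300}$.

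Let $h'=(\phi'^*g(t')-g_{z'})/\ep$. On $\{\barf\le3\Lambda\}$ it converges smoothly to $\Lie_{Y-Y'}\bg$. This limit vanishes on $\{\barf\le\Lambda\}$, and its derivatives are at most $C_je^{\barf/200}$. Outside $\{\barf\le3\Lambda\}$ we have $\sigma=\mathrm{Id}$, so $|\nabla^jh'|\le C_je^{f_z/300}$. There $f_z\ge\Lambda$ eventually, by (F1). So for a large fixed $\Lambda$ we eventually have
$$|\nabla^jh'|\le\tfrac12e^{f_{z'}/100}\qquad(j\le10)$$
on the whole required domain, with respect to $g_{z'}$.

By construction $(f(t')\circ\phi'-f_{z'}-c')/\ep\to0$ in $L^2(B)$, and $c'\to0$. Finally $E_{z'}/\ep$ tends locally to $DE(\partial_\zeta(g_z,f_z)|_{z=0})=DE(h_\infty,k_\infty)=0$. So $e(z')=o(\ep)$, again by (W2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Decrease $\ep_*$ so that all the preceding statements apply, and let $\ep_0$ be much smaller than $\ep_*$. By Definition \ref{limit} and \eqref{below}, there is a $(0,\ep_0)$-good time $t_0$ with $\delta(t_0)\le\ep_*\ep_0$. Define
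$$t_{j+1}=t_j',\qquad\ep_{j+1}=\max\{\ep_j/2,\ \delta(t_{j+1})/\ep_*\},\qquad S_j=\sum_{i\ge j}\ep_i^2.$$
No time lies in more than two of the intervals $[t_i,t_i+8]$. So by \eqref{below} the sums $S_j$ are finite, and
$$S_j\le\ep_j^2+\tfrac14S_j+2\ep_*^{-2}\big(\mu-\W(t_{j+1})\big).$$

Put $z_0=0$. Suppose that for all $j\le J$ the time $t_j$ is $(z_j,\ep_j)$-good, with $|z_j|+\ep_j\le\ep_*$. Proposition \ref{improve} provides $z_{j+1}$ with $|z_{j+1}-z_j|\le C\ep_j$ such that $t_{j+1}$ is $(z_{j+1},\ep_{j+1})$-good. Lemma \ref{entropy} gives
\begin{equation}\label{loj}
S_j\le C\ep_j^{1+\theta}=C(S_j-S_{j+1})^{(1+\theta)/2}\qquad(j\le J).
\end{equation}
Let $\gamma=\theta/(1+\theta)$. By concavity, $S_j^\gamma-S_{j+1}^\gamma\ge\gamma S_j^{\gamma-1}\ep_j^2\ge\ep_j/C$. Hence $\sum_{i=j}^J\ep_i\le CS_j^\gamma$. In particular
$$|z_{J+1}|+\ep_{J+1}\le CS_0^\gamma+S_0^{1/2}\le C\ep_0^\theta\le\ep_*$$
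if $\ep_0$ is small enough. So the induction continues for all $J$.

By \eqref{loj}, $S_j$ decays exponentially if $\theta=1$, and $S_j\le Cj^{-(1+\theta)/(1-\theta)}$ otherwise. Thus $z_j\to z_\infty$, and $\ep_j+|z_j-z_\infty|\le CS_j^\gamma$ decays at the asserted rate. Since $e(z_j)\to0$, the pair $(g_{z_\infty},f_{z_\infty})$ is a soliton.

For $t\in[t_j+1,t_{j+1}+1)$, let $\phi_t$ now denote the gauge of Proposition \ref{gauge} started at $t_j$. That proposition and Lemma \ref{potential} give smooth convergence to $(g_{z_\infty},f_{z_\infty})$, with the asserted rate for the metrics. The image of a fixed ball in any limit soliton has definite $\nu_t$-measure. By Theorem \ref{known} it stays at bounded distance from $\phi_t(B)$. Hence every limit soliton, $X$ included, is isometric to $(g_{z_\infty},f_{z_\infty})$ by a map that preserves the potentials. We compose $\phi_t$ with such an isometry.

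It remains to prove the last statement of Theorem \ref{main}. We have
\begin{equation}\label{modified}
\partial_t\Theta_t^*(g,f)=-\Theta_t^*(2E,\tr E),
\end{equation}
and $\Theta_t^*\nu_t$ is constant. Choose $\Lambda$ so large that $D\subset\{\barf<\Lambda-1\}$, the sublevel sets of $\barf$ from level $\Lambda-1$ on are connected, and $D'=\{\barf\le\Lambda\}$ has measure greater than $3/4$.

On the $j$-th time interval, $\phi_t^*E$ has bounded space-time derivatives on compact sets, and its $L^2$ norm there is at most $C\ep_j$. By interpolation each $C^l$ norm is at most $C\ep_j^{1-\eta}$, for any $\eta>0$. The decay of $\sum_{i\ge j}\ep_i$ and H\"older's inequality on dyadic blocks show that $\sum\ep_j^{1-\eta}<\infty$ for small $\eta$. So all $C^l$ norms of $\phi_t^*E$ on $\{\barf\le\Lambda+2\}$ are integrable in time.

Fix a large $T$ and put $\psi_t=\Theta_t\circ\Theta_T^{-1}\circ\phi_T$ on $D'$. The connected set $\psi_t(D')$ meets $\phi_t(D')$, since both have measure greater than $1/2$. So it stays in $\phi_t\{\barf<\Lambda+2\}$ as long as $f<\Lambda+1$ on it. By \eqref{modified} and continuity, $|f(t)\circ\psi_t-\barf|\le\frac12$ for all $t\ge T$. By \eqref{modified} again, $\psi_t^*(g,f)$ converges smoothly.

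A subsequence of $\phi_t^{-1}\circ\psi_t$ converges to an isometric embedding $\iota$ of the interior of this limit into $(X,\bg,\barf)$, with $|\barf\circ\iota-\barf|\le\frac12$. The connected set $\{\barf<\Lambda-1\}$ meets the image of $\iota$ and misses its boundary, so it lies in the image. Take $\phi=\Theta_T^{-1}\circ\phi_T\circ\iota^{-1}$.
\end{proof}

\subsection{The compact and the formally rigid cases}

We will cut off tensors of polynomial growth as follows. Let $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and put $\chi_z=\chi(|z|^\sigma\barf)$. Given finitely many $T\in\PP$, choose $\sigma>0$ so small that
\begin{equation}\label{cut}
(1+r)^2|z|\,|\nabla^j(\chi_zT)|\le C_j|z|^{1/2}\quad\text{for all }j.
\end{equation}
We also have $|z|\partial_z\chi_z=\OO(1)$, and $(1-\chi_z)T=\OO(|z|^p)$ for every $p$. So cutting off a perturbation of size $|z|$ gives (F1) and (F2), and does not change any Taylor expansion in $z$.

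\begin{proposition}\label{rigid}
A soliton of bounded curvature that is compact or formally rigid is weakly integrable.
\end{proposition}

\begin{proof}
We may assume $K\ne0$. Describe a normalized pair by $(h,\rho)$, where $g=\bg+h$ and $\nu=(1+\rho)\bnu$. The gradient of $\W$ in $L^2(\bg,\bnu)$ is $(A,H)$, where
$$A=-(1+\rho)\,\bg g^{-1}Eg^{-1}\bg,\qquad H=V-\int V\,d\bnu.$$
Let $\mathcal S$ consist of the $(h,\rho)$ with $\dv h=0$ and with $\rho$ orthogonal to constants and linear functions. Let $\Pi$ be the orthogonal projection to $\mathcal S$. It preserves $\PP$, by Lemma \ref{linear}. By \eqref{DE} and \eqref{DV}, the linearization of $\Pi(A,H)$ on $\mathcal S$ is $(\frac12Lh,-2P\rho)$. Its kernel is $K$, and it is invertible on $\mathcal S\cap K^\perp\cap\PP$.

Solving degree by degree, we obtain formal power series in $z\in K$, with coefficients in $\PP$, such that
\begin{equation}\label{LS}
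(h,\rho)-(z,0)\in\mathcal S\cap K^\perp,\qquad\Pi(A,H)=(\kappa(z),0),\quad\kappa(z)\in K.
\end{equation}
The difference $(h,\rho)-(z,0)$ starts in degree two, which will give (F3). If $\widehat\W(z)$ is the formal entropy of this series, \eqref{LS} shows that $\kappa=\nabla\widehat\W$.

By \eqref{LS}, $(A,H)=(\kappa+\Lie_Y\bg,\alpha)$ with $\alpha$ linear. The Bianchi identity becomes
\begin{equation}\label{bianchi}
2\dv\Lie_Y\bg+\nabla\alpha=\mathcal N_z(\kappa+\Lie_Y\bg),
\end{equation}
where $\mathcal N_z$ is a linear operator of first order whose coefficients vanish at $z=0$. The left side determines $(\Lie_Y\bg,\alpha)$: if it vanishes, pair it first with $\nabla\alpha$ and then with $Y$. Apply a linear left inverse to \eqref{bianchi} and iterate. Writing $\kappa=\sum\kappa_iv_i$ in a basis of $K$, we find
\begin{equation}\label{ideal}
E=-\sum_i\kappa_i(z)\big(v_i+T_i(z)\big),\qquad T_i\in\PP[[z]],\quad T_i(0)=0.
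\end{equation}

\medskip\noindent\emph{Case 1. $X$ is formally rigid.}
By \eqref{ideal}, a nonzero formal arc $z(s)$ through $0$ with $\kappa(z(s))=0$ would give a nontrivial formal deformation. So there is none. We use the real Nullstellensatz for formal power series \cite[Chapter IV]{Ru}: if $u\in\R[[z]]$ vanishes on every real formal arc on which an ideal $I$ vanishes, then $u^{2p}+\sum u_i^2\in I$ for some $p\ge1$ and some $u_i\in\R[[z]]$. We apply it to $u=|z|^2$ and $I=(\kappa_i)$.

Let $Q$ be the Taylor polynomial of $\widehat\W$ of degree $8p+1$, and put $e(z)=|\nabla Q(z)|$. Truncating the identity from the Nullstellensatz gives $|z|^{4p}\le Ce(z)$ near $0$. Define $(g_z,f_z)$ by truncating $(h,\rho)$ at degree $8p$, multiplying by $\chi_z$, and dividing the measure by its mass. By \eqref{cut} this is a full family. Taylor's theorem and \eqref{ideal} give
$$E_z=-\nabla Q(z)+\OO\big(|z|e(z)+|z|^{8p+1}\big)=-\nabla Q(z)+\OO(|z|e(z)).$$
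Since $\nabla Q(z)\in K$, this proves (W1) and (W2). Also $\W_z=Q(z)+O(e(z)^2)$. The \L ojasiewicz gradient inequality $|Q-\mu|\le C|\nabla Q|^{1+\theta}$ now gives (W3).

\medskip\noindent\emph{Case 2. $X$ is compact.}
This is the usual reduction of \cite{Si}; compare \cite{SW,PS}. The analytic implicit function theorem in H\"older spaces solves \eqref{LS} exactly. There are no nonzero linear functions, so $H=0$. The equations $A=\kappa+\Lie_Y\bg$, $H=0$ and $\dv h=0$ form a Douglis--Nirenberg elliptic system for $(h,\rho,Y)$. Hence the family is smooth, with uniform bounds.

Take $Y$ orthogonal to the Killing fields. For small $z$, \eqref{bianchi} is an elliptic equation for $Y$, and it gives $Y=\OO(|z||\kappa|)$. So $E_z=-\kappa(z)+\OO(|z|e(z))$, where $e=|\kappa|=|\nabla_z\W_z|$. The function $\W_z$ is analytic, and we conclude as in Case 1.
\end{proof}

\begin{remark}\label{usual}
For compact $X$, integrability is usually defined by asking that each element of $K$ be tangent to a curve of solitons, with the potential allowed to vary. This implies integrability in the sense of Definition \ref{family}, by the argument of \cite[Lemma 1]{AS}. Indeed, the slice theorem \cite{PS} moves each curve into $\mathcal S$, and hence into the family of Case 2. The lowest homogeneous part of the analytic map $\kappa$ then vanishes in every direction. So $\kappa\equiv0$ and $E_z\equiv0$.
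\end{remark}

\subsection{The product case}

Let $X=N\times\R^m$ with $m\ge1$. In this subsection $f^\circ$ refers to $N$. Let $\mathcal H_d$ be the space of Hermite polynomials of degree $d$ on $\R^m$, on which $\Delta_f=-d/2$. Put
$$\omega=|x|^2/4-m/2\in\mathcal H_2,\qquad\mathcal E_d=\ker(L_N-d/2).$$
Only finitely many $\mathcal E_d$ are nonzero. If $d\ge1$ and $h\in\mathcal E_d$, then $\dv h$ is parallel by \eqref{comm}. It is therefore zero, by integration by parts.

On the components of a tensor that have a Euclidean index, $L$ acts as $\Delta_f$. For an element of $K(X)$ these components are thus parallel. They then form the Hessian of a quadratic expression in linear functions. A Hessian is orthogonal to $K(X)$, so they vanish. Separation of variables gives
$$K(X)=K(N)\oplus K',\qquad K'=\bigoplus_{d\ge1}\mathcal H_d\otimes\mathcal E_d.$$
Note that $\omega\Ric\in K'$. Below, variations of the metric in these directions keep the measure fixed.

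\begin{lemma}\label{cubic}
For $b=\sum b_d\in K'$,
$$\int_X\langle D^2E(b,b),\omega\Ric\rangle\,d\bnu=\frac18\sum_dd\int_X(f^\circ+d)|b_d|^2\,d\bnu.$$
\end{lemma}

\begin{proof}
Since $E=0$ and $DE(b)=0$, the left side is $-D^3\W(b,b,\omega\Ric)$. All derivatives below are Taylor coefficients with integrands in $\PP$, so we may integrate by parts freely.

We first work on $N$. Let $\W_N(g)$ be the entropy with the fixed measure $\nu_N$, and let $Z=\nabla f^\circ$ be the fixed soliton field. Take $h\in\mathcal E_d$ and $h'\in\mathcal E_{d'}$. Put $\lambda=d/2$, $\lambda'=d'/2$, and
$$I=\int\langle h,h'\rangle,\qquad J=\int f^\circ\langle h,h'\rangle,\qquad T=\int\tr(\Ric\,hh').$$
Then $\lambda I=\lambda'I$ and $\int\tr(\nabla^2f^\circ hh')=I/2-T$. We have $\int Z\langle h,h'\rangle=J$. Integrating $f^\circ(\langle Lh,h'\rangle-\langle h,Lh'\rangle)$ by parts, we obtain
\begin{equation}\label{drift}
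\int\langle h,\nabla_Zh'\rangle=\tfrac12(1+\lambda-\lambda')J.
\end{equation}

The linear map $\Xi g=\frac12(g-\Lie_Zg)$ sends $g_N$ to $\Ric$. For every $g$, the Bianchi identity gives
\begin{equation}\label{poho}
D\W_N(\Xi g)=-\tfrac12\int\tr E-\tfrac12\int f^\circ V.
\end{equation}
We differentiate this at $g_N$ in the directions $h,h'$. We have $D^2\W_N(h,\cdot)=\frac\lambda2\int\langle h,\cdot\rangle$. By \eqref{drift}, $\int\langle h,\Xi h'\rangle=T-\frac14(1+\lambda-\lambda')J$. So the left side of \eqref{poho} yields
$$D^3\W_N(h,h',\Ric)+\tfrac12(\lambda+\lambda')T-\tfrac18\big(\lambda+\lambda'+(\lambda-\lambda')^2\big)J.$$
On the right side, $\int\tr E=\W_N-\int f+\frac12\dim N$ has second derivative $\frac12(\lambda+1)I$. By \eqref{DV}, the first derivative of $\int f^\circ V$ is $\int\langle\nabla_g^2f^\circ-f^\circ E,h\rangle_g$. Differentiating again and using $\dv h=0$ gives
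$$\int\Big(\tfrac12\langle h,\nabla_Zh'\rangle-\tr(\nabla^2f^\circ hh')+\tfrac{\lambda'}2f^\circ\langle h,h'\rangle\Big)=\tfrac14(1+\lambda+\lambda')J-\tfrac12I+T.$$
Altogether,
\begin{equation}\label{third}
D^3\W_N(h,h',\Ric)=-\tfrac\lambda4I-\tfrac18\big(1-(\lambda-\lambda')^2\big)J-\tfrac12(1+\lambda+\lambda')T.
\end{equation}

Now consider a metric $g(x)+dx^2$ on $X$, and put $y=\log(dV_{g(x)}/dV_{g_N})$. Its scalar curvature is $R_{g(x)}-2\Delta_xy-|\partial_xy|^2-\frac14|\partial_xg|_g^2$. With the measure fixed, its potential is $\barf+y$. Hence
$$\W=\int_{\R^m}\Big(\W_N(g(x))-\frac14\int_N|\partial_xg|^2_{g(x)}\,d\nu_N\Big)d\nu_{\R^m}.$$
For $g=g_N+v$, the cubic part of $-\frac14|\partial_xg|_g^2$ is $\frac12\sum_i\tr(v\,\partial_iv\,\partial_iv)$. Let $p\in\mathcal H_d$ and $p'\in\mathcal H_{d'}$. This term contributes to $D^3\W(ph,p'h',\omega\Ric)$ the amount
$$T\int\big(p\,\partial p'\!\cdot\partial\omega+p'\partial p\cdot\partial\omega+\omega\,\partial p\cdot\partial p'\big)=\tfrac12(1+\lambda+\lambda')T\int pp'\omega.$$
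It cancels the contribution of the last term of \eqref{third}. Therefore
$$D^3\W(ph,p'h',\omega\Ric)=-\tfrac18\Big(dI+\big(1-(\lambda-\lambda')^2\big)J\Big)\int pp'\omega.$$
If $d\ne d'$, then $I=0$, and the last integral vanishes unless $|\lambda-\lambda'|=1$. So the expression is zero. If $d=d'$, then $\int pp'\omega=\frac12\int x\cdot\partial(pp')=d\int pp'$. The lemma follows.
\end{proof}

\begin{proposition}\label{product}
In case (c) of Theorem \ref{main}, $X$ is weakly integrable. If $m\ge1$, its exponent can be taken to be $\min\{\theta_N,\frac12\}$, where $\theta_N$ is the exponent of $N$.
\end{proposition}

\begin{proof}
Let $(g_a,f_a)$ and $e_N(a)$ be the family of Case 2 above if $N$ is compact. Otherwise take the family consisting of one point, with $e_N=0$ and $\theta_N=1$. This settles $m=0$, so let $m\ge1$. Let $L_a$ be the operator $L$ of $(g_a,f_a)$, or of its product with $\R^m$.

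Let $\mathcal E_d(a)$ be the sum of the eigenspaces of $L_a$ on $N$ with eigenvalues near $d/2$. The spectral projections depend smoothly on $a$. So there are smoothly varying $L^2$ isometries $\iota_a:\mathcal E_d\to\mathcal E_d(a)$ with $\iota_0=\mathrm{Id}$. Extend them to $K'$, and put $\Lambda_a=\iota_a^{-1}L_a\iota_a$. This is a symmetric endomorphism of $K'$, and $\Lambda_0=0$.

For $(g_a,f_a)$, the identities $\dv Lh=P\dv h$ and $L\Ric=\Ric$ hold up to terms containing $E_a$ or its derivatives as a factor. On a compact soliton $\Delta_f$ is strictly negative on $1$-forms, since there are no parallel ones. The first identity therefore gives $\dv\iota_ab=\OO(e_N(a)|b|)$ for $b\in K'$. By the second, projecting $\Ric(g_a)$ to $\mathcal E_2(a)$ and multiplying by $\omega$ produces $b_*(a)\in K'$ with
\begin{equation}\label{star}
b_*(a)\to\omega\Ric\quad\text{as }a\to0,\qquad|\Lambda_ab_*(a)|\le Ce_N(a).
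\end{equation}
For the one point family these statements are trivial.

For $z=(a,b)$ with $b\in K'$, define
$$g_z=g_a+dx^2+\chi_b\,\iota_ab,\qquad\nu_z=\nu_a\otimes\nu_{\R^m},\qquad e(z)=e_N(a)+|\Lambda_ab|+|b|^2.$$
By \eqref{cut} and the description of $K(X)$, this is a full family. By \eqref{DE},
\begin{equation}\label{expand}
E_z=E_a-\tfrac12\iota_a\Lambda_ab+\tfrac12D^2E(b,b)+\OO(|z|e(z)).
\end{equation}
This proves (W1). The bound $\OO(e(z))$ holds along the whole segment from $g_a+dx^2$ to $g_z$. So the first variation formula gives $|\W_z-\W_a|\le C|b|e(z)\le Ce(z)^{3/2}$, and (W3) follows.

For (W2), suppose $E_z/e(z)\to E_\infty\perp K(X)$ along a sequence $z\to0$. Pass to limits $E_a/e(z)\to E'$, $\Lambda_ab/e(z)\to y$ and $b/e(z)^{1/2}\to v$. By \eqref{expand},
$$E_\infty=E'-\tfrac12y+\tfrac12D^2E(v,v).$$
The tensor $E'$ does not depend on $x$, so $E'\perp K'$. By \eqref{star} and the symmetry of $\Lambda_a$, we have $y\perp\omega\Ric$. Pairing $E_\infty$ with $\omega\Ric$ and using Lemma \ref{cubic} and \eqref{sign} gives $v=0$. Pairing with $y$ then gives $y=0$. Hence $e_N(a)/e(z)\to1$, and $E'=E_\infty$ is a limit of $E_a/e_N(a)$ orthogonal to $K(N)$. This contradicts (W2) for $N$.
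\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (a), $X$ is weakly integrable with $\theta=1$. In cases (b) and (c) it is weakly integrable by Propositions \ref{rigid} and \ref{product}. Now apply Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
The inequality $f^\circ>-1$ implies \eqref{sign}. On a toric K\"ahler--Ricci soliton, $f^\circ$ is the linear function on the anticanonical moment polytope for which the weight $e^{-f^\circ}$ has barycenter $0$ \cite{WZ}. For the two surfaces, symmetry gives $f^\circ=cy$, where $y$ is a coordinate along the axis of symmetry of the polygon. The area has density $\varrho=2+y$ on $[-1,1]$ in the Koiso--Cao case, and $\varrho=2-|y|$ on $[-1,2]$ in the Wang--Zhu case.

The function $c\mapsto\int ye^{-cy}\varrho\,dy$ is decreasing, and it is positive at $c=0$. At $c=1$ it equals $e-9/e$ and $e-4+4/e^2$ respectively, and both numbers are negative. So $0<c<1$ and $f^\circ>-1$.

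The Feldman--Ilmanen--Knopf soliton has bounded curvature. Naff and Ozuch \cite{NO} proved that in dimension four the eigentensors of its operator $L$ with nonnegative eigenvalue are spanned by $\Ric$ and Lie derivatives of the metric. Thus $K(N)=0$, and $\mathcal E_d=0$ for $d\ge1$, $d\ne2$. Since $f^\circ+2=R+|\nabla f_N|^2>0$, \eqref{sign} holds. Proposition \ref{product} gives $\theta=\frac12$, hence $\beta=1$.
\end{proof}

\begin{thebibliography}{CMZ}\small
\bibitem[Ac]{Ac} A. Ache, On the uniqueness of asymptotic limits of the Ricci flow, arXiv:1211.3387.
\bibitem[AS]{AS} D. Adams, L. Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, Indiana Univ. Math. J. 37 (1988).
\bibitem[AA]{AA} W. Allard, F. Almgren, On the radial behavior of minimal surfaces and the uniqueness of their tangent cones, Ann. of Math. 113 (1981).
\bibitem[BE]{BE} D. Bakry, M. \'Emery, Diffusions hypercontractives, S\'eminaire de Probabilit\'es XIX (1985).
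\bibitem[Ba]{Bam} R. Bamler, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243.
\bibitem[BL]{BL} R. Bamler, Y. Lai, The PDE-ODI principle and cylindrical mean curvature flows, preprint.
\bibitem[CZ]{CZ} H.-D. Cao, D. Zhou, On complete gradient shrinking Ricci solitons, J. Differential Geom. 85 (2010).
\bibitem[CN]{CN} J. Carrillo, L. Ni, Sharp logarithmic Sobolev inequalities on gradient solitons and applications, Comm. Anal. Geom. 17 (2009).
\bibitem[CMZ]{CMZ} P.-Y. Chan, Z. Ma, Y. Zhang, On Ricci flows with closed and smooth tangent flows, arXiv:2109.14763.
\bibitem[ChZ]{ChZ} B.-L. Chen, X.-P. Zhu, Uniqueness of the Ricci flow on complete noncompact manifolds, J. Differential Geom. 74 (2006).
\bibitem[CIM]{CIM} T. Colding, T. Ilmanen, W. Minicozzi, Rigidity of generic singularities of mean curvature flow, Publ. Math. IH\'ES 121 (2015).
\bibitem[CM]{CM} T. Colding, W. Minicozzi, Singularities of Ricci flow and diffeomorphisms, arXiv:2109.06240.
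\bibitem[FL]{FL} H. Fang, Y. Li, Strong uniqueness and rectifiability of generalized cylindrical singularities in Ricci flow, arXiv:2605.17001.
\bibitem[HN]{HN} H.-J. Hein, A. Naber, New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow, Comm. Pure Appl. Math. 67 (2014).
\bibitem[Ko]{Ko} B. Kotschwar, An energy approach to the problem of uniqueness for the Ricci flow, Comm. Anal. Geom. 22 (2014).
\bibitem[Li1]{Li1} Y. Li, Parametrization of ancient Ricci flows with smooth compact tangent shrinkers, arXiv:2610.30939.
\bibitem[Li2]{Li2} Y. Li, Strong uniqueness of generalized cylindrical tangent flows, arXiv:2611.41106.
\bibitem[LYZ]{LYZ} Y. Li, L. Yan, W. Zhang, On the geometry of asymptotically conical Ricci shrinkers (II): strong uniqueness, arXiv:2610.41345.
\bibitem[LZ]{LZ} Y. Li, W. Zhang, On the rigidity of Ricci shrinkers, preprint, 2023.
\bibitem[Lu]{Lu} P. Lu, A local curvature bound in Ricci flow, Geom. Topol. 14 (2010).
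\bibitem[MM]{MM} C. Mantegazza, R. M\"uller, Perelman's entropy functional at Type I singularities of the Ricci flow, J. Reine Angew. Math. 703 (2015).
\bibitem[MT]{MT} J. Morgan, G. Tian, Ricci flow and the Poincar\'e conjecture, Amer. Math. Soc., 2007.
\bibitem[NO]{NO} K. Naff, T. Ozuch, Linear stability of the blowdown Ricci shrinker in 4D, arXiv:2509.05470.
\bibitem[Pe]{Pe} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem[PS]{PS} F. Podest\`a, A. Spiro, On moduli spaces of Ricci solitons, J. Geom. Anal. 25 (2015).
\bibitem[Ru]{Ru} J. Ruiz, The basic theory of power series, Vieweg, 1993.
\bibitem[Se]{Se} N. Sesum, Convergence of the Ricci flow toward a unique soliton, arXiv:math/0405398.
\bibitem[Si]{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).
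\bibitem[SW]{SW} S. Sun, Y. Wang, On the K\"ahler--Ricci flow near a K\"ahler--Einstein metric, J. Reine Angew. Math. 699 (2015).
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, Uniqueness of certain cylindrical tangent cones, arXiv:2012.02065.
\bibitem[WZ]{WZ} X.-J. Wang, X. Zhu, K\"ahler--Ricci solitons on toric manifolds with positive first Chern class, Adv. Math. 188 (2004).
\end{thebibliography}

\end{document}
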